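\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,url}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\nn}{\mathfrak{n}}

\title{Spaces of graph profiles are Euclidean balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for each $k$, the set of limiting densities of $k$-vertex induced subgraphs in large graphs is homeomorphic to a closed Euclidean ball. This determines the topological type of a region introduced by Erd\H{o}s, Lov\'asz and Spencer in 1979. Apart from six small cases, we prove the same for uniform hypergraphs, permutations and tournaments. The proof extends the method of contractive flows to flows that enter the interior only after a delay.
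\end{abstract}

\maketitle

\section{Introduction}
A large part of extremal graph theory concerns inequalities between subgraph densities, and the theory of graph limits has given these inequalities a geometric meaning, see \cite{Lov} and its bibliography. Those that involve graphs on at most $k$ vertices describe a single compact set. Our subject is the topology of this set.

The \emph{$k$-profile} of a graph is the distribution of the subgraph induced on $k$ random vertices. Denote by $X_k$ the set of limits of $k$-profiles of graphs whose orders tend to infinity. Erd\H{o}s, Lov\'asz and Spencer \cite{ELS} proved that the densities of connected graphs are coordinates on $X_k$, and that $X_k$ has nonempty interior in these coordinates. They asked about its topology, for instance whether it is locally arcwise connected and whether it is the closure of its interior. Later work has shown that $X_k$ is very complicated. Some two-dimensional projections are known \cite{GGH,HLN,Raz,Rei}, and already the edge--triangle region has infinitely many corners. Hatami and Norin proved that the validity of linear inequalities between densities is undecidable \cite{HN1}. They also asked how regular the boundaries of such regions are, and found that their restrictions to hyperplanes may have nowhere differentiable parts \cite{HN2}. To our knowledge the topological type of $X_k$ has remained unknown. We prove that $X_k$ is homeomorphic to a closed Euclidean ball for every $k$ (Theorem~\ref{main}). In particular, both questions from \cite{ELS} have positive answers.

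The method comes from Br\"and\'en's proof \cite{Br} that spaces of Lorentzian and real stable polynomials are balls, which builds on a construction of Galashin, Karp and Lam \cite{GKL}. See \cite{DS,EK,Lam} for other recent ball theorems. In \cite{Br} a Markov process acts linearly on the space, contracts it to an interior point, and moves the boundary into the interior at once. In Section~\ref{flow} we use disjoint unions, as in \cite{ELS}, to construct linear flows that imitate the replacement of random vertices by new ones. These flows are contractive (Lemma~\ref{contract}), but they move $X_k$ into its interior only after a delay (Lemma~\ref{delay}). By changing the flow we can make the delay as short as we like, and this gives a sequence of balls that approximate $X_k$. In Section~\ref{balls} we slide the boundary of each ball onto the next, in the spirit of Reifenberg \cite{Reif}. The limit is a cell-like map from a sphere onto the boundary of $X_k$, and the flows share enough invariants for a theorem of Edwards \cite{Edw} to apply.

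In Section~\ref{others} we deduce that the profile spaces of uniform hypergraphs, permutations and tournaments are balls, except in six small cases that we leave open. The dimensions of the last two spaces were determined in \cite{GKMP,KLPS}.

We close with some open problems.

\section{Profiles and the replacement flow}\label{flow}
Fix $k\geq 2$. The isomorphism classes of finite graphs form a monoid $\G$ under disjoint union, and we write $|F|$ for the number of vertices of $F$. With Section~\ref{others} in mind, we allow $\G$ to be any monoid, commutative or not, with a nonnegative integer size satisfying $|FG|=|F|+|G|$. We require that there are finitely many elements of each size, that only the identity $1$ has size zero, and that exactly one element $o$ has size one. An element of positive size is \emph{indecomposable} if it is not a product of two elements of positive size. For graphs this means connected.

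Let $\A=\A_0\oplus\cdots\oplus\A_k$ be the graded real algebra whose basis consists of the elements of size at most $k$, where products of larger size are zero. Give it the Euclidean norm for this basis. We write $x_j$ for the component of $x$ in $\A_j$, and define
$$
D_a(x)=\sum_{j=0}^k a^jx_j \quad (a\geq 0), \qquad \Lambda x=\sum_{j=0}^k jx_j .
$$
Then $D_a$ is an algebra homomorphism and $\Lambda$ is a derivation. A \emph{profile space} is a nonempty compact set $X\subset 1+o+\A_{\geq 2}$ such that
\begin{itemize}
\item[(P1)] $D_s(x)D_{1-s}(y)\in X$ for all $x,y\in X$ and $0\leq s\leq 1$, and
\item[(P2)] the set $\{x_j \mid x\in X\}$ spans $\A_j$, for each $j\leq k$.
\end{itemize}

Let $p(F,G)$ be the probability that $|F|$ distinct random vertices of the graph $G$ induce a copy of $F$. The numbers $p(F,G)$ with $|F|<k$ are linear functions of those with $|F|=k$. We may therefore identify the $k$-profile of $G$ with
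$$
\sum_{|F|\leq k}\frac{p(F,G)}{|F|!}\,F\in\A ,
$$
and regard $X_k$ as a compact subset of $\A$.

\begin{lemma}\label{graphs}
The set $X_k$ is a profile space.
\end{lemma}

\begin{proof}
Let $x,y\in X_k$ and $0<s<1$. The densities in a random induced subgraph of order $n$ have the densities of the host graph as their means, and have variance $O(1/n)$. Hence there are graphs $G_n$ and $H_n$, of orders $\lfloor sn\rfloor$ and $n-\lfloor sn\rfloor$, whose profiles tend to $x$ and $y$. A random set of $j$ vertices in their disjoint union has exactly $i$ vertices in $G_n$ with probability tending to $\binom ji s^i(1-s)^{j-i}$. Thus the profile of the union tends to $D_s(x)D_{1-s}(y)$, which proves (P1).

Let $F$ have vertices $1,\ldots,j$, and blow up the vertex $i$ to a large independent set of relative size $t_i$. The degree $j$ component of the limiting profile is a homogeneous $\A_j$-valued polynomial in $t_1,\ldots,t_j$, in which the coefficient of $t_1\cdots t_j$ is $F$. So $F$ lies in the span of the values of this polynomial on the simplex, and (P2) follows.
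\end{proof}

Until the end of Section~\ref{balls}, $X$ is an arbitrary profile space. By (P1), the set
$$
S=\{D_a(x)\mid a\geq 0,\ x\in X\}
$$
is a subsemigroup of the unipotent group $1+\A_{\geq 1}$.

\begin{lemma}\label{group}
There is a graded Lie subalgebra $\nn$ of $\A_{\geq1}$ such that $S$ is contained in the group $N=\exp\nn$ and has nonempty interior in $N$.
\end{lemma}

\begin{proof}
For $y^1,\ldots,y^p\in X$, consider the polynomial map
$$
\varphi:\RR_{>0}^p\to S,\qquad \varphi(a_1,\ldots,a_p)=D_{a_1}(y^1)\cdots D_{a_p}(y^p).
$$
The real Zariski closure of its image is irreducible and contains $1$. Choose $y^1,\ldots,y^p$ so that this closure, $N$, has maximal dimension. Appending a factor to $\varphi$ gives an irreducible set that contains $N$, and hence equals $N$. Thus $NS\subseteq N$, and $N$ is the Zariski closure of $S$.

The Zariski closure of a subsemigroup of an algebraic group is a subgroup. Being unipotent, $N$ is the exponential of its Lie algebra $\nn$. This algebra is graded, since $N$ is invariant under $D_a$ for all $a>0$. Finally $\varphi$ has Zariski dense image in $N$, so it is a submersion at some point.
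\end{proof}

Put
$$
V=o+\nn_{\geq2},\qquad M=\exp V=\{x\in N\mid x_1=o\},\qquad m=\dim \nn_{\geq 2}.
$$
Then $M$ is diffeomorphic to $\RR^m$, and $X=S\cap M$. Interiors and boundaries of subsets of $M$ are taken in $M$, while $S^\circ$ denotes the interior of $S$ in $N$. The map $(a,x)\mapsto D_a(x)$ identifies $\RR_{>0}\times M$ with an open subset of $N$, and $\RR_{>0}\times X$ with $S\setminus\{1\}$. Hence $X^\circ=S^\circ\cap M$ is nonempty. Since $SS^\circ\subseteq S^\circ$, we have the following criterion.
\begin{equation}\label{inward}
\text{\emph{A map $M\to M$ of the form $x\mapsto D_a(x)c$, with $c\in S^\circ$, sends $X$ into $X^\circ$.}}
\end{equation}
We fix a point $b\in X^\circ$ and write $\beta=\log b$.

A closed set $Z\subset M$ is \emph{locally $1$-coconnected} if each neighborhood $W$ of a point of $Z$ contains a neighborhood $W'$ of that point such that every loop in $W'\setminus Z$ is null-homotopic in $W\setminus Z$.

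\begin{lemma}\label{soft}
The space $X$ is path connected and is the closure of $X^\circ$. Its boundary is locally $1$-coconnected.
\end{lemma}

\begin{proof}
For $0\leq s<1$, let $\Phi_s(x)=D_{1-s}(x)D_s(b)$. This is an isotopy of $M$ starting at the identity, and $\Phi_s(x)\to b$ as $s\to1$. If $s>0$, then $\Phi_s(X)\subseteq X^\circ$ by \eqref{inward}, and consequently $\Phi_s^{-1}(M\setminus X^\circ)\subseteq M\setminus X$. The first sentence of the lemma follows.

Let $W$ be a neighborhood of $y\in\partial X$. Choose $s>0$ and an open ball $W'$ around $y$ so that $\Phi_t^{\pm1}(W')\subseteq W$ for $0\leq t\leq s$. After shrinking $W'$, we have $\Phi_s(W')\subseteq X^\circ$ and $\Phi_s^{-1}(W')\subseteq M\setminus X$. A loop in $W'\setminus\partial X$ lies either in $X^\circ$ or in $M\setminus X$. In the first case the maps $\Phi_t$ move it within $W\cap X^\circ$ into the contractible set $\Phi_s(W')$. In the second case use $\Phi_t^{-1}$.
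\end{proof}

The maps $\Phi_s$ do not form a flow. To obtain flows, we call a piecewise continuous map $v:[0,t]\to V$ a \emph{control of duration $t$}, and consider the linear equation
\begin{equation}\label{ode}
\dot x=xv-\Lambda x .
\end{equation}
The right hand side is tangent to $N$. Let $c(t)\in N$ be the solution with $c(0)=1$. Since $\Lambda$ is a derivation, the general solution is
\begin{equation}\label{solution}
x(t)=D_{e^{-t}}\big(x(0)\big)\,c(t).
\end{equation}
The degree one component of $c(t)$ is $(1-e^{-t})o$. Hence a control acts on $M$ by the homeomorphism $x(0)\mapsto x(t)$. A constant $v\in V$ defines a flow $T^v_t:M\to M$, $t\in\RR$, which we call a \emph{replacement flow}. For graphs and $v=o$, it describes the process in which each vertex is replaced at rate one by an isolated vertex. That process preserves $X_k$, but it converges to the profile of the edgeless graphs, which is a boundary point. This is why we need other choices of $v$.

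\begin{lemma}\label{contract}
For each $v\in V$ there is a point $z=z(v)\in M$ such that
$$
T^v_t(x)z^{-1}=D_{e^{-t}}(xz^{-1}),\qquad\text{for all } x\in M \text{ and } t\in\RR .
$$
\end{lemma}

\begin{proof}
We have $c_0=1$ and $\dot c_j=-jc_j+\sum_{i<j}c_iv_{j-i}$. By induction on $j$, the point $c(t)$ has a limit $z\in M$ as $t\to\infty$. Letting $t'\to\infty$ in $c(t'+t)=D_{e^{-t}}(c(t'))c(t)$ gives $z=D_{e^{-t}}(z)c(t)$. Now use \eqref{solution}.
\end{proof}

In the coordinate $\log(xz^{-1})\in\nn_{\geq2}$, the flow $T^v$ is thus the linear flow $e^{-t\Lambda}$. In particular it is a contractive flow in the sense of \cite{GKL}, with fixed point $z(v)$.

For $u\in V$ and $s>0$, let $u^{(s)}=s^{-1}D_s(u)\in V$. If a control has the form $v(t)=u(t/s)^{(s)}$, then
\begin{equation}\label{scale}
c(s\tau)=D_s\big(\hat c(\tau)\big),\qquad\text{where}\quad \frac{d\hat c}{d\tau}=\hat c\,u-s\Lambda\hat c,\quad \hat c(0)=1 .
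\end{equation}
The equation for $\hat c$ makes sense also for $s=0$. For $s=0$ and $u\equiv\beta$, its solution is $\exp(\tau\beta)$.

\begin{lemma}\label{delay}
There are a compact neighborhood $U$ of $\beta$ in $V$, a number $0<s_*\leq1$ and a positive integer $K$ with the following property. If $0<s\leq s_*$, then every control with values in $U^{(s)}$ and duration at least $Ks$ maps $X$ into $X^\circ$.
\end{lemma}

\begin{proof}
For $s=0$ and $u\equiv\beta$ we have $\hat c(1)=b\in S^\circ$. By continuous dependence we may choose $U$, $s_*$ and $K$ so that $\hat c(\tau)\in S^\circ$ whenever $u$ has values in $U$, $s\leq s_*$ and $1\leq\tau\leq1+1/K$. By \eqref{inward}, \eqref{solution} and \eqref{scale}, the conclusion then holds for durations between $s$ and $(1+1/K)s$. An interval of length $t\geq Ks$ splits into $\lfloor t/s\rfloor$ equal intervals of such a length.
\end{proof}

For $0<s\leq s_*$, let $Y(s)$ be the closure of the union of the images of $X$ under all controls as in Lemma~\ref{delay}. This is a compact subset of $X$, and on it the flows act without delay.

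\begin{proposition}\label{inner}
The set $Y=Y(s)$ is a closed ball, and $\partial Y$ is homeomorphic to $\Sp^{m-1}$. Let $v$ be in the interior of $U^{(s)}$. Then $z(v)\in Y^\circ$, and there is a continuous function $\tau:M\setminus\{z(v)\}\to\RR$ such that
$$
T^v_t(x)\in
\begin{cases}
M\setminus Y & \text{if } t<\tau(x),\\
\partial Y & \text{if } t=\tau(x),\\
Y^\circ & \text{if } t>\tau(x).
\end{cases}
$$
If $x\in X$, then $\tau(x)\leq Ks$.
\end{proposition}

\begin{proof}
Every control with values in $U^{(s)}$ maps $Y$ into $Y$. Let $y\in Y$ and $t>0$. A point close to $T^v_t(y)$ is the end of a path $x(\cdot)$ in $M$ that starts at $y$ and is $C^1$-close to the orbit of $y$. This path solves \eqref{ode} for the control $x^{-1}(\dot x+\Lambda x)$, which has values in $V$ and is uniformly close to $v$. Hence
\begin{equation}\label{strict}
T^v_t(Y)\subseteq Y^\circ,\qquad\text{for all } t>0.
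\end{equation}
The point $z(v)$ is a limit of points of $Y$ and is fixed by the flow, so it lies in $Y^\circ$.

By Lemma~\ref{contract}, the orbit of $x\neq z(v)$ tends to $z(v)$ in forward time and to infinity in backward time. Let $\tau(x)$ be the first time at which it lies in $Y$. The three cases follow from \eqref{strict}. They show that the sets $\{\tau<t\}$ and $\{\tau>t\}$ are open, so that $\tau$ is continuous. The bound on $\tau$ holds because $T^v_{Ks}(X)\subseteq Y$.

Each nonconstant orbit meets $\partial Y$ exactly once, and it meets the unit sphere in the coordinate $\log(xz(v)^{-1})$ exactly once. This gives a homeomorphism between the two. Rescaling along orbits, as in \cite[Lemma~2.3]{GKL}, extends it to a homeomorphism between $Y$ and the unit ball.
\end{proof}

\section{Balls of graph profiles}\label{balls}
A limit of balls need not be a ball, so we must compare the balls $Y(s)$ for different $s$. Assume for now that $m\geq2$. Choose $0<q<1$ so close to $1$ that $\beta^{(q)}$ lies in the interior of $U$. For $j\geq 0$ put
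$$
s_j=s_0q^j,\qquad Y_j=Y(s_j),\qquad v^j=\beta^{(s_j)},\qquad T^j=T^{v^j},\qquad z^j=z(v^j),
$$
where $0<s_0\leq s_*$ will be fixed in a moment. Both $v^j$ and $v^{j+1}$ lie in the interior of $U^{(s_j)}$. Thus Proposition~\ref{inner} applies to $Y_j$ with either of the flows $T^j$ and $T^{j+1}$.

\begin{lemma}\label{absorb}
Let $O$ be an open subsemigroup of a simply connected nilpotent Lie group $N$, and let $b\in O$. If $Q\subset N$ is compact, then $b^LQ\subseteq O$ for all sufficiently large integers $L$.
\end{lemma}

\begin{proof}
The open sets $b^{-L}O$ increase with $L$, so it suffices to show that they cover $N$. A central element $g$ may be written as $h^n$, where $h$ is central and so close to $1$ that $bh\in O$. Then $b^ng=(bh)^n\in O$.

For general $g$ we use induction on $\dim N$. The statement for the quotient of $N$ by its center gives an integer $L$ and a central element $h$ with $b^Lgh\in O$. We also have $b^nh^{-1}\in O$ for some $n$. The product of these two elements is $b^{n+L}g$.
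\end{proof}

\begin{lemma}\label{nested}
There is an integer $L>K$ such that, if $s_0$ is sufficiently small, then
$$
T^i_{Ls_i}(X)\subseteq Y_j^\circ,\qquad\text{for all } j\geq i\geq0 .
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{absorb}, there is an integer $L>K$ such that the compact set
$$
\{b^LD_\theta(b^{-K})\mid 0\leq\theta\leq1\}
$$
lies in $S^\circ$. Let $\hat c_s$ be the solution in \eqref{scale} for $u\equiv\beta$. By \eqref{solution}, the map $T^j_{-Ks_j}\circ T^i_{Ls_i}$ has the form $x\mapsto D_a(x)c$, where
$$
D_{1/s_i}(c)=D_{\exp(Ks_j)}\big(\hat c_{s_i}(L)\big)\,D_{s_j/s_i}\big(\hat c_{s_j}(-K)\big).
$$
As $s\to0$ we have $\hat c_s(L)\to b^L$ and $\hat c_s(-K)\to b^{-K}$. Hence, if $s_0$ is small, then $c\in S^\circ$ for all $j\geq i\geq 0$. By \eqref{inward},
$$
T^i_{Ls_i}(X)\subseteq T^j_{Ks_j}(X^\circ).
$$
The set on the right is open and is contained in $Y_j$.
\end{proof}

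Fix $s_0$ as in Lemma~\ref{nested}, with $Ls_0\leq1$. Below, $C$ denotes constants that do not depend on $i$ and $j$. The elements $v^j$ are bounded and \eqref{ode} is linear, so
\begin{equation}\label{speed}
\|T^j_t(x)-x\|\leq C|t|,\qquad\text{for all } x\in X \text{ and } |t|\leq1 .
\end{equation}

Each nonconstant orbit of $T^{j+1}$ meets both $\partial Y_j$ and $\partial Y_{j+1}$ exactly once. We obtain a homeomorphism
$$
\partial Y_j\to\partial Y_{j+1},\qquad y\mapsto T^{j+1}_{\sigma_j(y)}(y),
$$
with $\sigma_j$ continuous. The last statement of Proposition~\ref{inner}, applied to $Y_{j+1}$ and to $Y_j$, gives $|\sigma_j|\leq Ks_j$. The orbit segment between $y$ and its image starts, in the direction of the flow, where the orbit enters one of the two balls, and it ends where the orbit enters the other. Therefore
\begin{equation}\label{segment}
\text{\emph{this segment lies in }} X\setminus(Y_j^\circ\cap Y_{j+1}^\circ).
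\end{equation}

Let $\Sigma=\partial Y_0$. Define maps $f_u:\Sigma\to X$, for real $u\geq0$, by $f_0(p)=p$ and
$$
f_{j+\theta}(p)=T^{j+1}_{\theta\sigma_j(f_j(p))}\big(f_j(p)\big),\qquad 0\leq\theta\leq1 .
$$
For integers $j$, the map $f_j$ is a homeomorphism onto $\partial Y_j$. By \eqref{speed}, the maps $f_u$ converge uniformly to a map $f=f_\infty$, and
\begin{equation}\label{close}
\|f_u(p)-f(p)\|\leq Cs_i,\qquad\text{for all } u\geq i .
\end{equation}
In particular $f_u(p)$ is continuous on $\Sigma\times[0,\infty]$.

Let $P_i:M\setminus\{z^i\}\to\partial Y_i$ be the projection along the orbits of $T^i$, and define
$$
g_i=f_i^{-1}\circ P_i:M\setminus\{z^i\}\to\Sigma,\qquad R_i=X\setminus T^i_{Ls_i}(X).
$$
Then $g_i$ is continuous and $g_i\circ f_i$ is the identity. Moreover $z^i\notin R_i$, and $\partial X\subseteq R_i$ by Lemma~\ref{nested}.

\begin{lemma}\label{limit}
We have $f(\Sigma)=\partial X$, and $f_u(\Sigma)\subseteq R_i$ for $i\leq u\leq\infty$. Furthermore
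\begin{equation}\label{retract}
\|f(g_i(x))-x\|\leq Cs_i,\qquad\text{for all } x\in R_i .
\end{equation}
\end{lemma}

\begin{proof}
Let $x\in X^\circ$. By \eqref{speed}, there is an open neighborhood $W$ of $x$ such that $T^j_{-Ks_j}(W)\subseteq X$ for all large $j$. Then $W\subseteq Y_j^\circ$, so $W$ does not meet $f_j(\Sigma)$. Hence $f(\Sigma)\subseteq\partial X\subseteq R_i$. For finite $u\geq i$, the inclusion $f_u(\Sigma)\subseteq R_i$ follows from \eqref{segment} and Lemma~\ref{nested}.

Let $x\in R_i$, and write $P_i(x)=T^i_\tau(x)$. Then $\tau\leq Ks_i$. Also $\tau>-Ls_i$, since $T^i_{-Ls_i}(x)$ is not in $X$, and so not in $Y_i$. Thus $\|P_i(x)-x\|\leq Cs_i$ by \eqref{speed}. Since $P_i(x)=f_i(g_i(x))$, the bound \eqref{retract} follows from \eqref{close}. It shows that each point of $\partial X$ is a limit of points in the compact set $f(\Sigma)$.
\end{proof}

A nonempty compact subset of a manifold is \emph{cell-like} if it can be contracted to a point in each of its neighborhoods.

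\begin{lemma}\label{celllike}
The set $f^{-1}(y)$ is cell-like for each $y\in\partial X$.
\end{lemma}

\begin{proof}
By Lemma~\ref{limit} we may define a homotopy
$$
H(p,u)=g_i(f_u(p)),\qquad p\in f^{-1}(y),\quad i\leq u\leq\infty .
$$
It starts at the inclusion of $f^{-1}(y)$ in $\Sigma$, and ends at the constant map with value $g_i(y)$. By \eqref{close} and \eqref{retract} we have $\|f(H(p,u))-y\|\leq Cs_i$. Since $\Sigma$ is compact, $H$ takes place in any given neighborhood of $f^{-1}(y)$ once $i$ is large enough.
\end{proof}

A metric space has the \emph{disjoint disks property} if any two continuous maps from the closed two-dimensional disk into it can be uniformly approximated by continuous maps with disjoint images. Let $n_j$ be the number of indecomposable elements of size $j$, and put
$$
d=\sum_{j=2}^k\max(n_j-1,0).
$$

\begin{lemma}\label{ddp}
We have $m\geq d$. If $d\geq6$, then $\partial X$ has the disjoint disks property.
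\end{lemma}

\begin{proof}
Let $I\subseteq\A$ be the span of the indecomposable elements, and let $\pi:\A\to I$ be the coordinate projection. It kills all products of two elements of $\A_{\geq1}$. Hence
$$
\pi(xy)=\pi(x)+\pi(y),\qquad \pi(x)=\pi(\log x),\qquad \pi(xv)=\pi(v),
$$
for $x,y\in N$ and $v\in\nn$. The subspace $\pi(\nn)$ is graded and contains $\pi(X)$, so it equals $I$ by (P2).

Let $E\subseteq I$ be the span of the homogeneous components of $\pi(\beta)$, and let $\bar\pi:\A\to I/E$ be the induced map. The operators $D_a$ and $\Lambda$ act on $I/E$. The space $E$ contains $o$ and has dimension at most one in each degree. Therefore $\dim I/E\geq d$ and $\bar\pi(\nn_{\geq2})=I/E$. In particular $m\geq d$.

Since $\bar\pi(v^j)=0$, equation \eqref{ode} gives
$$
\bar\pi\circ T^j_t=D_{e^{-t}}\circ\bar\pi,\qquad\text{for all } j \text{ and } t.
$$
The point $f(g_i(x))$ is obtained from $x$ by following the flows $T^i,T^{i+1},\ldots$ for times with an absolutely convergent sum. It follows that
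\begin{equation}\label{invariant}
\bar\pi\big(f(g_i(x))\big)\in\{D_a(\bar\pi(x))\mid a>0\},\qquad\text{for all } x\in M\setminus\{z^i\}.
\end{equation}

Suppose $d\geq6$. Let $\alpha,\gamma$ be continuous maps from the disk to $\partial X$, and let $\varepsilon>0$. By \eqref{retract}, there are an index $i$ and an open set $W$, with $\partial X\subseteq W\subseteq M\setminus\{z^i\}$, such that $f\circ g_i$ moves each point of $W$ by less than $\varepsilon$. Approximate $\alpha$ and $\gamma$ within $\varepsilon$ by smooth maps $\alpha'$ and $\gamma'$ into $W$. The set
$$
\big\{D_a\big(\bar\pi(\gamma'(y))\big)-\bar\pi(\alpha'(x))\ \big|\ a>0, \text{ and } x,y \text{ in the disk}\big\}
$$
is a smooth image of a five-dimensional manifold with corners, so it has measure zero in $I/E$. Hence there are arbitrarily small $w\in\nn_{\geq2}$ for which $\bar\pi(w)$ lies outside this set. For such a $w$, the map $\alpha''(x)=\alpha'(x)\exp(w)$ has values in $W$ and is within $\varepsilon$ of $\alpha'$, and
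$$
\bar\pi(\alpha''(x))\neq D_a\big(\bar\pi(\gamma'(y))\big),\qquad\text{for all } a,x,y .
$$
By \eqref{invariant}, the maps $f\circ g_i\circ\alpha''$ and $f\circ g_i\circ\gamma'$ have disjoint images in $\partial X$. They are within $3\varepsilon$ of $\alpha$ and $\gamma$.
\end{proof}

It remains to apply two classical results of geometric topology. Part (a) below is elementary for $m=2$, and is due to Moore for $m=3$ and to Edwards \cite{Edw} for $m\geq6$, see \cite[Sections~24 and~25]{Dav}. Part (b) is the Schoenflies theorem for $m=2$. In higher dimensions it combines the local flatness theorems of Bing \cite{Bing} for $m=3$, and of \v{C}ernavski\u{\i} and Daverman for $m\geq5$, with the generalized Schoenflies theorem of Brown, see \cite{DV}.

\begin{theorem}\label{classical}
Let $Z$ be a compact subset of $\RR^m$, where $m\geq2$.
\begin{itemize}
\item[(a)] Suppose there is a continuous surjection $\Sp^{m-1}\to Z$ with cell-like fibers. If $m\leq3$, or if $m\geq6$ and $Z$ has the disjoint disks property, then $Z$ is homeomorphic to $\Sp^{m-1}$.
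\item[(b)] Suppose $Z$ is homeomorphic to $\Sp^{m-1}$ and is locally $1$-coconnected. If $m\neq4$, then the union of $Z$ and the bounded component of its complement is homeomorphic to a closed ball.
\end{itemize}
\end{theorem}

\begin{theorem}\label{general}
Let $X$ be a profile space. If $m\leq3$ or $d\geq6$, then $X$ is homeomorphic to a closed Euclidean ball of dimension $m$.
\end{theorem}

\begin{proof}
If $m\leq1$, then $X$ is a point or an interval by Lemma~\ref{soft}. Let $m\geq2$. By Proposition~\ref{inner} and Lemmas~\ref{limit}, \ref{celllike} and \ref{ddp}, the map $f:\Sigma\to\partial X$ satisfies the hypotheses of Theorem~\ref{classical}(a). Hence $\partial X$ is a sphere of dimension $m-1$, and $M\setminus\partial X$ has two components. The set $X^\circ$ is nonempty, bounded, and both open and closed in $M\setminus\partial X$, so it is the bounded component. Now apply Lemma~\ref{soft} and Theorem~\ref{classical}(b).
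\end{proof}

\begin{theorem}\label{main}
For each $k\geq2$, the space $X_k$ of limiting $k$-profiles of graphs is homeomorphic to a closed Euclidean ball.
\end{theorem}

\begin{proof}
We use Lemma~\ref{graphs} and Theorem~\ref{general}. The space $X_k$ embeds in the simplex of probability distributions on the graphs with $k$ vertices, and it contains an open subset of $M$. For $k\leq3$ there are at most four such graphs, so $m\leq3$. There are two connected graphs with three vertices and six with four vertices. Hence $d\geq1+5=6$ for $k\geq4$.
\end{proof}

By \cite{ELS}, the dimension of this ball is the number of connected graphs with at least $2$ and at most $k$ vertices.

\section{Balls of hypergraph, permutation and tournament profiles}\label{others}
Profiles of $r$-uniform hypergraphs and of tournaments are defined as for graphs. The $k$-profile of a permutation is the distribution of the pattern formed by $k$ random entries. In each case the isomorphism classes form a monoid as in Section~\ref{flow}. For hypergraphs the product is the disjoint union. For tournaments it is the disjoint union together with all arcs from the first factor to the second, and the indecomposable elements are the strongly connected tournaments. For permutations it is the direct sum, in which the second factor is placed above and to the right of the first. The last two monoids are not commutative.

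\begin{theorem}\label{mainothers}
Let $k\geq 2$. The space of limiting $k$-profiles is homeomorphic to a closed Euclidean ball for
\begin{enumerate}
\item permutations, if $k\neq3$,
\item tournaments, if $k\neq5$, and
\item $r$-uniform hypergraphs with $r\geq3$, unless $k=r+1$ and $r\leq6$.
\end{enumerate}
\end{theorem}

\begin{proof}
A substructure of a product is the product of the substructures induced in the two factors. So (P1) follows as in Lemma~\ref{graphs}. For (P2), blow up each entry of a permutation to an increasing run, each vertex of a tournament to a transitive tournament, and each vertex of a hypergraph to a block of vertices. In the last case the new edges are the transversals of the blocks of the old edges. A set with one element from each block induces the original structure, which is all that was used in Lemma~\ref{graphs}.

We check the hypothesis of Theorem~\ref{general}. As before, $m$ is less than the number of structures of size $k$.

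For permutations, $m\leq1$ if $k=2$. Since $n_4=13$, we have $d\geq12$ if $k\geq4$.

There are at most four tournaments of each order $k\leq4$, so $m\leq3$ in these cases. Since $n_6=35$, we have $d\geq34$ if $k\geq6$.

For hypergraphs, $m\leq1$ if $k\leq r$. A hypergraph on $r+1$ vertices is determined by its number of edges, and is connected precisely when this number is at least two. Thus $n_{r+1}=r$, and $d\geq6$ if $k\geq r+1$ and $r\geq7$. In the complete hypergraph on $r+2$ vertices, any two edges meet and each vertex lies in at least six edges. It therefore stays connected if at most four edges are removed, and so $n_{r+2}\geq5$. Hence $d\geq(r-1)+4\geq6$ if $k\geq r+2$.
\end{proof}

\section{Discussion}
The hypothesis on $m$ and $d$ in Theorem~\ref{general} is used only in the final passage from a cell-like map to a ball. In the six cases excluded from Theorem~\ref{mainothers}, we still know that the space is the closure of its interior, and that its boundary is a locally $1$-coconnected cell-like image of a sphere. We do not know whether these six spaces are balls. A particularly concrete one is the five-dimensional space of densities of patterns of length three, whose projections were studied in \cite{KKRW}. We expect the hypothesis to be unnecessary.

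\begin{conjecture}
Every profile space is homeomorphic to a closed Euclidean ball.
\end{conjecture}

Extremal problems often involve only a few of the graphs with at most $k$ vertices, and then one studies a projection of $X_k$.

\begin{question}
Let $F_1,\ldots,F_n$ be pairwise nonisomorphic connected graphs with at least two vertices. Is the set of limits of the vectors $(p(F_1,G),\ldots,p(F_n,G))$, as $|G|\to\infty$, homeomorphic to a closed Euclidean ball?
\end{question}

Theorem~\ref{main} answers this when the list consists of all connected graphs with at least $2$ and at most $k$ vertices.

Finally, the homeomorphisms in \cite{Br,GKL} are explicit, whereas ours depend on Theorem~\ref{classical}. The map $f$ of Section~\ref{balls} is explicit, but we have not shown that it is injective.

\begin{question}
Can the flows be chosen so that $f$ is a homeomorphism? Is there a homeomorphism between $X_k$ and a closed ball that is H\"older continuous in both directions?
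\end{question}

\end{document}
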